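\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=30truemm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\mld}{\operatorname{mld}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
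\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title[Precise inversion of adjunction and log canonical centers]
{Precise inversion of adjunction and the codimension of log canonical centers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14E30; Secondary 14B05, 14E18, 14J45}
\keywords{minimal log discrepancy, PIA conjecture, rational curves, arc spaces}

\begin{document}

\begin{abstract}
In every dimension, precise inversion of adjunction holds for a normal Cartier divisor $S$ if the non-klt locus of $S$ has dimension at most $\frac13\dim S$, or if the minimal log discrepancy is at most $\frac65$. Both constants are optimal. We deduce these results from a sharp bound on the failure of the conjecture for arbitrary log canonical pairs.
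\end{abstract}

\maketitle

\section{Introduction}

All varieties are defined over $\bC$. By the Lefschetz principle, our results on minimal log discrepancies hold over every algebraically closed field of characteristic zero.

Inversion of adjunction recovers the singularities of a pair from those of a divisor on it. Its precise form is the following statement.

\begin{conj}[PIA conjecture, cf.\ {\cite[17.3.1]{Kol92}}]\label{conj}
Let $(X,\Delta)$ be a log pair, let $S\not\subset\Supp\Delta$ be a normal Cartier prime divisor, and let $x\in S$ be a closed point. Then
$\mld_x(X,S+\Delta)=\mld_x(S,\Delta|_S)$.
\end{conj}

The left side is never larger than the right side. Equality is known for local complete intersections \cite{EMY03,EM04}, and for their finite quotients when $S$ is klt \cite{NS26a,NS26c}. Nakamura and Shibata found counterexamples in every dimension at least five \cite{NS26b}. They then proved the conjecture when $\dim X=4$, and in all dimensions when the left side is less than one \cite{NS26c}. The dlt case was deduced in \cite{GNS26} from the lower semi-continuity of minimal log discrepancies \cite{Lan26,Liu26}; the plt case is also in \cite{Liu26}.

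We study how far the conjecture holds when $S$ is not klt. Let $S^{\rm nk}$ be the closure of the non-klt locus of $S\setminus\Supp\Delta$.

\begin{thm}[$=$ Theorem~\ref{thm:PIA}]\label{intro:PIA}
Conjecture~\ref{conj} holds in each of the following cases:
\begin{enumerate}
\item $\dim_x S^{\rm nk}\le\frac13\dim S$;
\item $\mld_x(X,S+\Delta)\le\frac65$.
\end{enumerate}
\end{thm}

Since $S^{\rm nk}$ has codimension at least two in $S$, condition (1) is automatic when $\dim X\le4$. Thus (1) extends the main theorem of \cite{NS26c} to all dimensions. Neither constant can be increased (Examples~\ref{eg:third} and~\ref{eg:six}).

Both cases come from one inequality. Adjunction gives each log canonical center $Z$ of $(X,S+\Delta)$ a minimal log discrepancy $\mld_x(Z)$ (Definition~\ref{def:center}). For $Z=S$, this is $\mld_x(S,\Delta|_S)$.

\begin{thm}[$=$ Theorem~\ref{thm:ineq}]\label{intro:ineq}
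In Conjecture~\ref{conj}, suppose that $(X,S+\Delta)$ is log canonical. Then
\[
\mld_x(X,S+\Delta)\ \ge\ \min_Z\Bigl(\mld_x(Z)+\tfrac12\codim_SZ\Bigr),
\]
where $Z$ runs over $S$ and the log canonical centers of $(S,\Delta|_S)$ that pass through $x$ and are not contained in $\Supp\Delta$.
\end{thm}

In every codimension at least two, there are examples in which equality is attained at a center $Z\ne S$. We expect equality in general, but we do not prove it.

The coefficient $\frac12$ comes from a theorem on Fano varieties. In it, the \emph{type} of a curve at a point is the list of its contact orders with the exceptional divisors of a resolution, and $A$ is the corresponding log discrepancy.

\begin{thm}[$=$ Theorem~\ref{thm:two}]\label{intro:two}
Let $G$ be a klt Fano variety and let $v$ be a type. There is a free curve $\bP^1\to G$ which maps $\bG_m$ to the smooth locus, has type $v$ at $0$, and has a type $w$ at $\infty$ with $A(w)\le\frac12\dim G$.
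\end{thm}

Our main external input is the existence of very free rational curves in the smooth locus of a klt Fano variety \cite{Xu26,CT26}. Lower semi-continuity is used only for Theorem~\ref{intro:PIA}(1).

The proof of Theorem~\ref{intro:two} is modeled on quantum cohomology. It uses Givental's spaces of polynomial maps \cite{Giv96} and an asymptotic topological recursion relation. The number $\frac12\dim G$ reflects the vanishing of the diagonal entries of the grading operator in an idempotent basis \cite{Dub96}. No Gromov--Witten theory is needed in the proof.

Section~\ref{sec:pre} fixes notation and proves a smoothing lemma. Section~\ref{sec:curves} proves Theorem~\ref{intro:two}. Section~\ref{sec:arcs} uses it to degenerate arcs into an anticanonical divisor. Section~\ref{sec:PIA} proves Theorems~\ref{intro:PIA} and~\ref{intro:ineq} and gives the examples.

\section{Preliminaries}\label{sec:pre}

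\subsection{Notation}

\begin{itemize}
\item Our terminology is that of \cite{Kol13}. Klt varieties are $\bQ$-Gorenstein. An open subset is \emph{big} if its complement has codimension at least two.

\item For a klt variety $V$, we fix a big open subset $U\subset V_{\rm reg}$ and a log resolution $\pi\colon\tilde V\to V$. We take $\pi$ to be the blow-up of an ideal $\mathfrak a$ cosupported on $V\setminus U$. We write $\tilde V\setminus U=E=\sum E_i$, and assume that all intersections of the $E_i$ are connected.

\item A curve or arc $\gamma$ meeting $U$ has at each point a \emph{type} $v=(\ord\gamma^*E_i)_i$. The point is \emph{special} if $v\ne0$. We put $A(v)=\sum_i a_{E_i}(V)\ord\gamma^*E_i$.

\item Let $(F,B)$ be a klt pair with standard coefficients, projective over an affine base, with $L=-(K_F+B)$ ample. Its \emph{cone} is $\Spec\bigoplus_{i\ge0}H^0(\lfloor iL\rfloor)$. The cone is klt and has a canonical form of weight one. Over a big open subset of $F$, it is a $\bG_m$-torsor over the orbifold of $(F,B)$. Conversely, the projective quotient of a klt cone by an action free in codimension one is a klt Fano variety. See \cite[Sections 3.1 and 9.3]{Kol13}.
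\end{itemize}

\subsection{Minimal log discrepancies}

For a closed subset $\Sigma$, we write $\mld_\Sigma$ for the infimum of the log discrepancies of divisors with center contained in $\Sigma$. This number does not decrease under adjunction to a divisor of coefficient one \cite[17.2]{Kol92}. We call this \emph{easy adjunction}.

\begin{defi}[cf.\ \cite{FH23}]\label{def:center}
Let $Z$ be a log canonical center of a log canonical pair, and let $P$ be a prime divisor over $Z$. Let $T$ be a log canonical place with center $Z$, equipped with its adjunction boundary. Denote by $a_P(T)$ the log canonical threshold of the pullback of $P$ over the generic point of $P$, computed on a crepant model of $T$. Define $\mld_x(Z)$ as the infimum of $a_P(T)$ over all $T$ and all $P$ with center $x$. If $Z=\{x\}$, put $\mld_x(Z)=0$.
\end{defi}

A \emph{cylinder} on $V$ means an irreducible locally closed cylinder $\Theta$ in the arc space of $\tilde V$. We shrink cylinders so that the orders of vanishing under consideration are constant. Put
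\[
A_{V,B}(\Theta)=\codim\Theta+\ord_\Theta\bigl(K_{\tilde V}-\pi^*(K_V+B)\bigr).
\]
If the valuation $\ord_\Theta$ is nontrivial, it is a positive integral multiple of a divisorial valuation, and its log discrepancy is at most $A_{V,B}(\Theta)$. Equality holds for the cylinder of general arcs with a given contact order with a divisor. See \cite{ELM04}.

\subsection{Rational curves}

\begin{thm}[{\cite{Xu26}, \cite[Corollary 6.2]{CT26}}]\label{thm:KM}
The smooth locus of a klt Fano variety of positive dimension contains a very free rational curve.
\end{thm}

\begin{rmk}\label{rmk:orb}
Let $(F,B)$ be a projective log Fano pair with standard coefficients. Then its orbifold, over any big open subset where it is smooth, is covered by nonconstant maps from $\bP^1$. To see this, apply Theorem~\ref{thm:KM} to the projective quotient of the product of its cone with $\bA^2$. Move the curve off subsets of codimension two, and project.
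\end{rmk}

Rational curves on $V$ with prescribed special points $x_i$ and types $v_i$ are the sections of a smooth morphism to $\bP^1$ with general fiber $U$. The normal bundle of such a section is $\gamma^*T_{\tilde V}(-\log E)$. We call $\gamma$ \emph{free} if this bundle is nef, and \emph{very free} if it is ample. A general member of a dominant family is free, and the family then has dimension
\begin{equation}\label{eq:dim}
-K_V\cdot\gamma+\dim V-\textstyle\sum A(v_i).
\end{equation}

A collection of types is \emph{admissible} if some free curve realizes it with no other special points. Suppose that $V$ is Fano. We can attach the curves of Theorem~\ref{thm:KM} to a section and smooth the resulting comb (see \cite{HT06}). It follows that every collection is contained in an admissible one, and that an admissible collection is realized with arbitrarily positive normal bundle. Gluing at a general point shows that unions of admissible collections are admissible.

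The next proof follows the idea, used in \cite{Xu26}, of descending curves along an MMP with root structures.

\begin{lem}\label{lem:smooth}
For each klt variety $V$ there is an integer $\kappa>0$ with the following property. A free curve with types $v_i+\kappa v_i'$ at points $x_i$ and no other special points is a limit, in $\operatorname{Hom}(\bP^1,V)$, of curves with types $v_i$ at $x_i$ and no other special points.
\end{lem}

\begin{proof}
The $(K_{\tilde V}+E)$-MMP over $V$ contracts every component of $E$ \cite{BCHM10}. Number the components in the order of contraction. We define integers $\kappa_h$ by descending induction.

Consider the model on which $E_h$ is about to be contracted, with the plt boundary $E_h+\sum_{i>h}(1-1/\kappa_i)E_i$. Outside codimension three, this model underlies a smooth orbifold $\mathcal Y$ with roots of order $\kappa_i$ along $E_i$ for $i>h$, and $E_h$ gives a smooth divisor $\mathcal E\subset\mathcal Y$. The general fibers of the contraction of $E_h$ are log Fano. By Remark~\ref{rmk:orb}, $\mathcal E$ is covered by a family of free contracted curves $\ell$. Put $\kappa_h=-\mathcal E\cdot\ell>0$, and let $\kappa=\prod\kappa_h$.

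By freeness, we can move the contacts $\kappa v_i'$ away from the $x_i$. Outside the $x_i$, the curve then lifts to the root stack of $\tilde V$ with orders $\kappa_h$. A general member of a dominant family of such curves has nef deformation bundle. Hence each of its additional special points is a contact of order $\kappa_h$ at a general point of some $E_h$. It suffices to exchange one such point for contacts with later divisors.

Attach $\ell$ at this point. The resulting curve is the special fiber of the blow-up of $\bP^1\times\Spec\bC[[z]]$ at a point. We extend the map so that, near $\ell$, the divisor $\mathcal E$ pulls back to $\kappa_h\ell$. The obstructions lie in $H^1$ of a bundle whose restriction to $\ell$ is the nef bundle $T_{\mathcal Y}(-\log\mathcal E)|_\ell$. On the other component, it has colength one in a nef bundle. So this $H^1$ vanishes.

Near $\ell$, the smoothing misses $\mathcal E$. Its general deformation avoids subsets of codimension two there, and therefore meets only the divisors $E_i$ with $i>h$, with orders divisible by $\kappa_i$. Since $\ell$ is contracted on $V$, the original curve is a limit of these curves.
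\end{proof}

\section{Rational curves with two special points}\label{sec:curves}

In this section, we prove Theorem~\ref{intro:two} by breaking curves of large degree through two general points. Let $G$ be a klt Fano variety of dimension $n$, embedded so that $-K_G\sim_\bQ\iota\,\cO(1)$. Fix very general points $y_1,y_2$ of its affine cone and nonzero types $v_1,\dots,v_m$. Implied constants never depend on the degree $j$.

\subsection{Spaces of polynomial maps}

For $\nu=1,2$, let $\bA_\nu$ be the affine space parametrizing a vector-valued polynomial $\gamma_\nu(t)=y_\nu t^j+\cdots$ and $m$ positions. The positions are denoted by $u_i$ for $\nu=1$ and by $x_i$ for $\nu=2$. Give the positions weight one, and the coefficient of $t^i$ weight $j-i$. Then $\bG_m^2$ acts on $\bA_1\times\bA_2$.

For a subvariety $Z\subset\bA_1\times\bA_2$, define
\[
\vol Z=\sum_a\vol_a(Z)\,\alpha^a\beta^{\dim Z-a}
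\]
as follows. Pull $Z$ back to the cover which extracts a $w$-th root of every coordinate of weight $w$. Count its points on $a$ general affine hyperplanes from the first factor and $\dim Z-a$ from the second, and divide by the degree of the cover. We extend $\vol$ linearly to cycles, pushing forward from normalizations when necessary.

The coefficients of $\vol$ are nonnegative and do not increase under specialization. For invariant $Z$, the polynomial $\vol Z$ is the equivariant multiplicity at the origin. Thus a rational function $h$ of weight $(p,q)$ satisfies
\begin{equation}\label{eq:cut}
\vol\dv_Z(h)=(p/\alpha+q/\beta)\vol Z.
\end{equation}
Inequalities of polynomials are understood coefficientwise. Iterating \eqref{eq:cut} gives a B\'ezout inequality: the components of codimension $c$ of a subset of $Z$ defined by equations of weights at most $(p,p)$ have total volume at most $(p/\alpha+p/\beta)^c\vol Z$.

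Let $M_j\subset\bA_1\times\bA_2$ be the closure of the set of points such that:
\begin{itemize}
\item $z=u_ix_i$ is nonzero and independent of $i$;
\item $\gamma_2$ has no base points and defines a curve in $G$ whose special points are the distinct points $x_i$, of types $v_i$;
\item $\gamma_2(0)=\varphi y_1$ for a scalar $\varphi$, and $\gamma_1(t)=\varphi^{-1}t^j\gamma_2(z/t)$.
\end{itemize}
Put $d=\iota j-\sum A(v_i)$. Then $M_j$ has pure dimension $d-n+m+1$, and it maps to $\bB=\{u_1x_1=\dots=u_mx_m\}$.

Let $\Lambda\subset\bC^m$ be a linear subspace meeting the torus, which we always replace by a very general torus translate. Let $M_\Lambda\subset M_j$ and $\bB_\Lambda\subset\bB$ be the closures of the loci where $z\ne0$ and $x\in\Lambda$. When $\Lambda$ is a line, we write $M^1$ for $M_\Lambda$.

Finally, let $W_j(w)$ be the closure of the set of base point free polynomial maps of degree $j$ to $G$, with leading coefficient $y_\nu$, which have type $w$ at $0$ and no other special points. It has dimension $\iota j-A(w)$. Let $\|W_j(w)\|$ be the coefficient of its volume multiplied by $(\iota j-A(w))!$.

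Starting from $\dv_{M_j}(z)$, we \emph{cut} each component by a nonzero position coordinate, that is, we replace it by the divisor of that coordinate. We repeat this until all positions vanish. Components on which all positions vanish are called \emph{final}.

\subsection{Local structure of the boundary}

\begin{lem}\label{lem:local}
The cycles in this process, and the cycle $\dv_{M^1}(z)$, have the following properties.
\begin{enumerate}
\item At a general point of a component, $\gamma_\nu=t^{j-j_\nu}\bar\gamma_\nu$ with $\bar\gamma_\nu$ base point free. The special points of $\bar\gamma_\nu$ other than $0$ are the nonzero positions. They are distinct and have the prescribed types. The types $w_\nu$ at $0$ and the integer $j-j_1-j_2\ge0$ are bounded.
\item The multiplicities of the components are bounded.
\item The final components with given $j_\nu$ and $w_\nu$ are irreducible components of boundedly many subsets of $W_{j_1}(w_1)\times W_{j_2}(w_2)$, each defined by equations of weight $O(j)$.
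\end{enumerate}
\end{lem}

\begin{proof}
We let $(y_1,y_2)$ vary over $G\times G$, and regard our objects as maps from the curves $\{t_1t_2=z\}\subset\bP^1\times\bP^1$. We use induction on the number of cuts.

Let $F$ be a component being cut by a function $h$, and let $N$ be a component of $\dv(h)$ on its normalization. Put $b=h$, except for $M^1$, where we put $b=(u_1,x_1)$. Near a general point of $N$, choose analytic coordinates $(\zeta,c,\mathbf p)$ such that $N=(\zeta=0)$ and $b$ is a generically finite function of $(\zeta,c)$. The coordinate $c$ occurs only for $M^1$, and in that case $\bG_m^2$ permutes the fibers $N_c$. So $N_c$ always dominates $G\times G$.

Choose a form $s$ such that $(s\ne0)$ lies in $U$ and has \'etale coordinates $\xi=(\xi_1,\dots,\xi_n)$. On each curve, the vectors $\partial\xi/\partial p_i$ generate a sheaf $\cN$ of $n$-tuples of rational functions. It has rank $n$ on every component, and $H^1(\cN)=0$ because it is globally generated. Write $\ind_P\cN$ for its index relative to $\cO^n$ at $P$, so that $\chi(\cN)=n+\sum_P\ind_P\cN$.

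The \emph{expected lattice} at a smooth point is $\gamma^*T_{\tilde G}(-\log E)$, enlarged by $d\gamma/dt$ at a special point whose position is not fixed by $b$. Along with the lemma, we prove:
\begin{itemize}
\item[(a)] The tangent space of $N_c$ is $H^0(\cN)$, and $\cN$ is the expected lattice away from the node.
\item[(b)] Suppose that $c$ does not occur, and substitute small polynomials $\mathbf p(t_1,t_2)$ for $\mathbf p$ on $N$. The resulting germs of $\xi$ at the node fill, at each finite level, a branch of a cylinder of Laurent series with tangent space $\cN$. This cylinder belongs to a finite list independent of $j$.
\end{itemize}

\emph{Step 1: away from the node.}
To account for base points, let $\hat\cN$ be generated by the vectors $\partial(\xi,\log s)/\partial p_i$ and the Euler vector $(0,1)$. The number $\ind_P\hat\cN-\ind_P\cN$ bounds the number of independent tangent vectors which only move a base point at $P$. Therefore
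\[
\dim N_c\le n+\ind_{\rm node}\cN+\sum_{P\ne{\rm node}}\ind_P\hat\cN .
\]
Each index on the right is at most the sum of the nearby indices for $\zeta\ne0$, by semi-continuity of the length of a cokernel. By \eqref{eq:dim}, or by (a) for $F$, the resulting upper bound is at most $\dim N_c$. Hence equality holds throughout, and these cokernels are flat over the parameter space.

Let $P$ be a smooth point of the curve. Choose the local coordinate $t$ so that a special point fixed by $b$, if there is one, is constant. For $\zeta\ne0$, the derivative $\partial\gamma/\partial\zeta$ lies in $\hat\cN$ near $P$. By flatness, it does so also across $\zeta=0$. Thus there is a holomorphic vector field
\[
\theta=\partial_\zeta+\textstyle\sum_i a_i(\zeta,c,\mathbf p,t)\partial_{p_i}
\quad\text{with}\quad\theta\gamma\in\cO\cdot\gamma .
\]
Its flow identifies the evaluation maps for $\zeta=0$ and for $\zeta\ne0$, up to a unit. Hence no base point, new special point, collision or change of type occurs at $P$. This proves (a) and the description of the special points in (1).

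Counting tangent vectors on a single component shows that the $\bar\gamma_\nu$, for fixed $y_\nu$, vary in dimension at most
\begin{equation}\label{eq:proj}
\iota j_\nu+m-\operatorname{lct}(G;s)\ord_0s(\bar\gamma_\nu).
\end{equation}
For fixed $(y_1,y_2)$, we have $\dim N=\iota j+O(1)$. So $j-j_1-j_2$ and $\ord_0s(\bar\gamma_\nu)$ are bounded. This proves (1). It also bounds the number of zeros of $s\circ\gamma$ which approach the node as $\zeta\to0$.

\emph{Step 2: a local model.}
Put $t=t_1+t_2$ and $q=(t\prod(t-\theta_i))^K$, where the $\theta_i$ are the values of $t$ at these zeros. The pole orders and indices of $\cN$ near the node are bounded. We can therefore choose a bounded $K$ such that $q\xi$ is regular and $q\cO^n\subset\mathfrak m_P\cN$ at every zero $P$ of $q$. This holds both for $\zeta=0$ and for $\zeta\ne0$.

Now substitute small polynomials $\mathbf p(t_1,t_2)$ of large bounded degree for $\mathbf p$. On its branch, each approaching zero has coordinate $\zeta^\lambda\cdot({\rm unit})$ with $\lambda\in\bQ_{>0}$. By the implicit function theorem, it persists under the substitution with the same type. We obtain a holomorphic map
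\[
J=(b,\ q,\ q\xi\bmod q^2)
\]
from the space of substituted germs to a fixed affine space. For fixed $(\zeta,c)$, its rank is the length $l$ of $\cN/q\cO^n$ near the node. By Step 1, $l$ is the same for $\zeta=0$ and for $\zeta\ne0$.

For $\zeta\ne0$, the substitution can be prescribed independently at the distinct zeros of $q$. So the image of $J$ fills a branch of the constructible set defined by prescribing the type of the jet at each zero. When $F$ consists of nodal curves, the condition at the node is given by (b). Only finitely many such sets occur. Let $\cD$ be the normalization of the relevant component of the closure.

Choose an $l$-dimensional space of substitutions, with coordinates $\mathbf p'$, which maps isomorphically to $\cN/q\cO^n$ at $\zeta=0$. The germ with coordinates $(\zeta,c,\mathbf p')$ has dimension $\dim\cD$. On $\zeta=0$, the map $J$ is an immersion. Indeed, otherwise $\partial_c$ would fix $b$ and define an element of $H^0(\cN)$, so by (a) the map $N\to F$ would not be generically finite.

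It follows that the local ring of $\cD$ at the image point $o$ is a normal ring between $\bC\{h,c',\mathbf p''\}$ and $\bC\{h^{1/e},c',\mathbf p''\}$. Here $e=\ord_Nh$, and $c',\mathbf p''$ are functions on $\cD$ restricting to coordinates on $\zeta=0$. Hence $\cD$ is smooth at $o$, with a coordinate $h^{1/e'}$. The integer $e'$ is bounded, since there are finitely many $\cD$. The divisor $\cD_0=(h^{1/e'}=0)$ gives (b) for $N$.

\emph{Step 3: multiplicities.}
Consider all branches of the cycle being cut which pass through our point and have the same $(\cD,o)$. Let $H$ be the reduced union of their graphs over $\cD$.

On a tangent vector to $H$, impose the $1+\dim c$ linear conditions that its image in $T_o\cD$ lie in the span of the $\partial_{p_i'}$. The corresponding variation of $\xi$ then lies in $\cN$ at the node. It lies in $\cN$ elsewhere too, since the types are constant on $H$. It also determines the tangent vector. By (a), the tangent space of $H$ has dimension at most $\dim F$.

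So $H$ is smooth, and $h^{1/e'}$ is a coordinate on it. Thus each $(\cD,o)$ accounts for one branch, of multiplicity $e'$. Only boundedly many points $o$ lie over a given jet. This proves (2).

The same tangent estimate shows that a final $N$ is, near its general point, the whole locus of pairs of curves whose jet lies on the branch $(\cD_0,o)$. Stratify the image of $\cD$ so that the normalization map is an \'etale cover over each stratum. Then $N$ is a component of the preimage of the closure of a stratum. This preimage is defined by equations of bounded degree in the coefficients of the $\bar\gamma_\nu$. Taking their bihomogeneous parts proves (3).
\end{proof}

\subsection{Volume estimates}

Take $\kappa$ as in Lemma~\ref{lem:smooth}. From now on, $v_1,\dots,v_m$ consists of a nonempty admissible collection, together with two copies of each nonzero type that is admissible by itself and has all entries less than $\kappa$.

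Let $R=\sum R_a\alpha^a\beta^{D-a}$ with $D=\iota j+O(1)$. We write $R=O(\theta)$ if $a!(D-a)!R_a=O(\theta)$ uniformly for $a/D$ in compact subsets of $(0,1)$. We use $\asymp$ in the same way. Multiplication by $\alpha$ or $\beta$ raises this order by a factor $j$.

For a prime divisor $Z\subset(z=0)$ on the normalization of $M_\Lambda$, put
\[
\mu_Z=\ord_Zz,\qquad e_Z=\bigl(\iota\ord_Z\varphi-\textstyle\sum A(v_i)\ord_Zx_i\bigr)/\mu_Z .
\]
The relation between $\gamma_1$ and $\gamma_2$ gives
\begin{equation}\label{eq:slope}
j_1\le\ord_Z\varphi/\mu_Z\le j-j_2 .
\end{equation}
Combining this with \eqref{eq:proj}, we obtain for $M_j$ that
\begin{equation}\label{eq:bdd}
e_Z=a+O(1)\quad\text{whenever }\vol_a(Z)\ne0 .
\end{equation}
The same holds for $M_\Lambda$. Indeed, the estimate applies to each boundary divisor of $M_j$ containing the image of $Z$, and $\ord_Z\varphi/\mu_Z$ lies between the extreme values of this ratio on those divisors.

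\begin{lem}\label{lem:harnack}
For infinitely many $j$ there is $\Phi_j>0$ such that $\vol M_j\asymp j^{m+1}\Phi_j$, and such that the final cycles of Lemma~\ref{lem:local} have volume $O(\Phi_j)$.
\end{lem}

\begin{proof}
By \eqref{eq:cut} and \eqref{eq:bdd}, the coefficients of $R=\vol M_j$ satisfy
\[
dR_a=(a+O(1))(R_a+R_{a+1}).
\]
So consecutive normalized coefficients differ by a factor $1+O(1/j)$. This defines $\Phi_j\ge0$ with $\vol M_j\asymp j^{m+1}\Phi_j$.

Near a general point, the types are determined by the order of $\mathfrak a$ at the $x_i$. Hence $M_j$ is a union of components of a set defined by equations of weight $O(j)$. B\'ezout's inequality and Stirling's formula give $\Phi_j\le C^j$ for a constant $C$.

Let $w'$ be the reduction of a type $w$ modulo $\kappa$. By Lemma~\ref{lem:smooth}, $W_j(w)\subset W_j(w')$. It is a union of components of the locus defined by a lower bound on $\ord_0\mathfrak a$. So $\|W_j(w)\|=O(\|W_j(w')\|)$ for bounded $w$. By Lemma~\ref{lem:local}, each normalized coefficient of a final cycle is therefore bounded by a sum of boundedly many products $\|W_{j_1}(w_1')\|\,\|W_{j_2}(w_2')\|$.

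We bound such a product by gluing. Remove the nonzero $w_\nu'$ from the collection. The remaining $m_0$ types, among them $v_1$ say, are realized by a very free family of some fixed degree $j_0$. Join general members of the $W_{j_\nu}(w'_\nu)$, at general points, by a member of this family. Let $D_0$ be the dimension of the space of choices of the middle curve.

The deformations of this chain are unobstructed, and its smoothings lie in $M_{j'}$ with $j'=j_1+j_0+j_2$. The smoothing parameters of the nodes are $u_1$ and $x_1$. We cut $M_{j'}$ successively by:
\begin{itemize}
\item $m_0-1$ linear forms in the $x_i$, which fix the positions on the middle curve;
\item $D_0$ general linear forms in the coefficients of $\gamma_2(x_1t)$, which have weight $(0,j')$ and leave finitely many middle curves;
\item the functions $u_1$ and $x_1$.
\end{itemize}
At each step we keep the components which contain our chains. The result contains the product of the $W_{j_\nu}(w'_\nu)$, with an extra factor $\bA^1$ of weight one for each nonzero $w_\nu'$. By \eqref{eq:cut},
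\[
\|W_{j_1}(w_1')\|\,\|W_{j_2}(w_2')\|=O(\Phi_{j'}).
\]

In particular, $\Phi_j>0$ for infinitely many $j$. Taking $j_0$ large, we see that the final cycles have volume $O(\max_{j\le j'\le j+c}\Phi_{j'})$ for a constant $c$. Since $\Phi_j\le C^j$, this maximum is $O(\Phi_j)$ for infinitely many $j$ with $\Phi_j>0$.
\end{proof}

We restrict to these $j$ and write $\Phi=\Phi_j$. Let $I\subset[m]=\{1,\dots,m\}$. We say that a boundary divisor $Z$ of the normalization of $M_j$ has \emph{class $I$} if it dominates the component of $(z=0)\subset\bB$ with coordinates $u_i$ for $i\in I$ and $x_i$ for $i\notin I$. Let $f_Z$ be the volume of its general fiber. Put
\[
f_I=\sum_Z\mu_Zf_Z,\qquad g_I=\sum_Z\mu_Z(e_Z-\alpha\partial_\alpha)f_Z,\qquad f=\frac{\vol M^1}{\alpha\beta},
\]
where the sums run over the divisors of class $I$. These polynomials have degree $d-n$. Apply \eqref{eq:dim} to the two components, and use \eqref{eq:slope}. This gives
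\begin{equation}\label{eq:kun}
A(w_1)\le e_Z-a\le n-A(w_2)\quad\text{whenever }(f_Z)_a\ne0 .
\end{equation}

The boundary divisors of $\bB_\Lambda$ correspond to the flats $I$ of the coordinate arrangement on $\Lambda$. Each is the product of a cone in the $u_i$, $i\in I$, and a linear space in the remaining $x_i$. Let $b_I$ be its volume, which is a monomial. Put $b_I=0$ if $I$ is not a flat.

\begin{lem}\label{lem:flat}
We have $f_I=f+O(\Phi/j)$. If $\dim\Lambda=k$, then
\begin{align*}
\vol M_\Lambda&=f\vol\bB_\Lambda+O(j^k\Phi),\\
\sum_Z\mu_Z(e_Z-\alpha\partial_\alpha)\vol Z&=\sum_I(b_Ig_I-f\,\alpha\partial_\alpha b_I)+O(j^{k-1}\Phi),
\end{align*}
where $Z$ runs over the boundary divisors of the normalization of $M_\Lambda$.
\end{lem}

\begin{proof}
By Kleiman transversality on the torus orbits of $\bB$, a divisor $Z$ of class $I$ restricts to a boundary divisor of $M_\Lambda$ with the same $\mu_Z$ and $e_Z$. The restriction has volume at least $b_If_Z$, as we see by specializing some hyperplanes to equations in the positions.

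Put $\varepsilon_\Lambda=\vol M_\Lambda-f\vol\bB_\Lambda$. Suppose that a linear form cuts out $\Lambda'\subset\Lambda$ and has order $n_I$ along the boundary divisors of $\bB_\Lambda$. Then \eqref{eq:cut} gives
\begin{equation}\label{eq:eps}
\varepsilon_\Lambda/\beta\ge\varepsilon_{\Lambda'}+\textstyle\sum_In_Ib_I(f_I-f).
\end{equation}

On $M^1$, the divisor of $x_1$ has volume $\alpha f$. It consists of the restrictions of the divisors of class $[m]$ and of final components. By Lemma~\ref{lem:harnack}, $0\le f-f_{[m]}=O(\Phi/j)$. The same holds for $f_\emptyset$.

For any other $I$, take the plane $\Lambda$ on which the coordinates in $I$ are proportional, and likewise those outside $I$. Choose $i\in I$ and $i'\notin I$. For general $c$, the divisor of $x_i-cx_{i'}$ on the normalization of $M_\Lambda$ is $M^1+\min(\dv x_i,\dv x_{i'})$. Comparing its volume with that of $\dv x_i$ gives $f_I\le f$.

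Now cut $\dv_{M_j}(z)$ down to final cycles. Those reached after fewer than $m$ cuts contribute $O(j^{m-1}\Phi)$ to its volume. Those reached after exactly $m$ cuts are parts of iterated specializations of the general fibers of divisors of some class $I$. Hence
\[
(1/\alpha+1/\beta)\,\varepsilon_{\bC^m}=\textstyle\sum_I\alpha^{|I|}\beta^{m-|I|}(f_I-f)+O(j^{m-1}\Phi).
\]
For a general flag from $\bC^m$ down to a line, only $I=[m]$ occurs in \eqref{eq:eps}. So $\varepsilon_{\bC^m}\ge-O(j^m\Phi)$. Since $f_I\le f$, we conclude that $f_I=f+O(\Phi/j)$ and $\varepsilon_{\bC^m}=O(j^m\Phi)$.

For arbitrary $\Lambda$, \eqref{eq:eps} now gives $\varepsilon_\Lambda\le O(j^k\Phi)$. On the other hand, $\vol\dv_{M_\Lambda}(z)\ge\sum b_If_I$. Thus $\varepsilon_\Lambda=O(j^k\Phi)$, and the total excess over the lower bounds $b_If_Z$ is $O(j^{k-1}\Phi)$. By \eqref{eq:bdd}, the operators $e_Z-\alpha\partial_\alpha$ are bounded on this excess. The last formula follows.
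\end{proof}

\subsection{Proof of Theorem~\ref{intro:two}}

\begin{prop}\label{prop:compare}
Let $v$ and $v'$ be nonzero types on $G$. There are types $w$ and $w'$ such that:
\begin{enumerate}
\item $\{v,w\}$ is admissible;
\item some admissible collection containing $v'$ remains admissible when one copy of $v'$ is replaced by $w'$;
\item $A(w)+A(w')\le n+1$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose the collection so that it contains $s>2n$ copies of each of $v$ and $v'$. Let $J$ index either set of $s$ copies. Let $\Lambda$ be a general plane on which the coordinates outside $J$ are proportional. Then $\vol\bB_\Lambda=\alpha\beta(\beta+s\alpha)$, and the nonzero $b_I$ are
\[
b_\emptyset=\beta^2,\qquad b_{[m]}=s\alpha^2,\qquad b_{[m]\setminus J}=b_{\{i\}}=\alpha\beta\quad(i\in J).
\]

Put $\mathcal L(R)=d\alpha R-\alpha\partial_\alpha((\alpha+\beta)R)$. By \eqref{eq:cut}, the left side of the last formula of Lemma~\ref{lem:flat} is $\mathcal L(\vol M_\Lambda/\alpha\beta)$. Take that formula for our plane, and subtract $\beta+s\alpha$ times the formula for a line. We obtain
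\[
\alpha\beta\Bigl(\sum_{i\in J}g_{\{i\}}+g_{[m]\setminus J}-g_{[m]}-sg_\emptyset\Bigr)=\mathcal L(R)+O(j\Phi),
\]
where $R=\varepsilon_\Lambda/\alpha\beta=O(\Phi)$ has degree $D=d-n+1$.

Put $r_a=a!(D-a)!R_a$. The coefficient of $\alpha^a$ in $\mathcal L(R)$, multiplied by $(a-1)!(D-a)!$, equals $r_{a-1}-r_a+O(\Phi/j)$. So its sum over $d/3\le a\le2d/3$ is $O(\Phi)$. The corresponding sum for $\alpha\beta f_I$ is of order $j\Phi$, and is independent of $I$ up to $O(\Phi)$.

Let $\delta_I$ be the ratio of the sums for $\alpha\beta g_I$ and $\alpha\beta f_I$. It is a weighted average of the numbers $e_Z-a$ in \eqref{eq:kun}, so $0\le\delta_I\le n$. We have shown that
\[
\sum_{i\in J}\delta_{\{i\}}+\delta_{[m]\setminus J}=\delta_{[m]}+s\delta_\emptyset+O(1/j).
\]
By symmetry, $\delta_{\{i\}}$ does not depend on $i\in J$. Hence $|\delta_{\{i\}}-\delta_\emptyset|\le n/s+O(1/j)$.

If $v_i=v$ and $v_{i'}=v'$, it follows that $\delta_{\{i\}}\le\delta_{\{i'\}}+1$ for large $j$. By \eqref{eq:kun}, some divisor of class $\{i\}$ has $A(w_1)\le\delta_{\{i\}}$, and some divisor of class $\{i'\}$ has $A(w_2)\le n-\delta_{\{i'\}}$. Take these two types as $w$ and $w'$.
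\end{proof}

\begin{thm}\label{thm:two}
For every type $v$ on $G$, there is a type $w$ such that $\{v,w\}$ is admissible and $A(w)\le n/2$.
\end{thm}

\begin{proof}
We may assume $v\ne0$. Let $l\ge3$ be a prime, and let $G'=G^l/(\bZ/l)$ be the quotient by cyclic permutation. It is a klt Fano variety. Each type on $G'$ has a monodromy in $\bZ/l$, and the monodromies of an admissible collection sum to zero.

We claim that a type $w'$ with nonzero monodromy satisfies $A(w')\ge n(l-1)/2$. Its monomial valuation lies below a divisor $D$ over $G^l$ that is fixed pointwise, and $A(w')\ge a_D(G^l)/l$. The center of $D$ on $\tilde G^l$ lies in the diagonal. Near the corresponding point of $\tilde G$, choose a frame $d\log\eta_1,\dots,d\log\eta_n$ of $\Omega_{\tilde G}(\log E)$.

The ratios of the $l$ copies of $\eta_h$ restrict to roots of unity on $D$, so they have logarithms in the completion at $D$. Take the Fourier transforms of these logarithms. We see that the $l$ copies of $d\log\eta_h$ span the same space as their sum and the differentials of $l-1$ eigenfunctions with distinct nontrivial characters. These eigenfunctions vanish along $D$ to orders at least $1,\dots,l-1$. Hence $a_D(G^l)\ge nl(l-1)/2$, proving the claim.

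Choose the resolution of $G'$ so that it extracts the product valuation $(v,\dots,v)$, and so that its open set lies in the image of $U^l$. Apply Proposition~\ref{prop:compare} to this valuation, which has zero monodromy, and to a type with nonzero monodromy. By the claim, we obtain a free two-pointed curve whose second type $\tilde w$ satisfies $A(\tilde w)\le n(l+1)/2+1$.

This family lifts to $G^l$, and gives $l$ dominant families on $G$ with types $v$ and $w_i$. Comparing dimensions by \eqref{eq:dim} gives $\sum A(w_i)\le A(\tilde w)$. So some $A(w_i)$ is at most $n/2+(n+2)/2l$. The values of $A$ are discrete, so it remains to take $l$ large.
\end{proof}

\section{Limits of arcs}\label{sec:arcs}

In this section, we degenerate arcs while controlling their log discrepancies. Let $V$ be a klt variety and let $\Theta$ be a cylinder on $V$.

\begin{defi}\label{def:limit}
An arc $\gamma$ meeting $U$ is a \emph{limit} of $\Theta$ if $\gamma(t)=\Gamma(t,0)$ for some $\Gamma\colon\Spec\bC[[t,z]]\to V$ which maps $(t\ne0)$ into $U$ and whose arc over $\bC((z))$ lies in $\Theta$.
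\end{defi}

The order of an ideal along a limit is at least its order along $\Theta$.

\begin{lem}\label{lem:limit}
\begin{enumerate}
\item Whether $\gamma$ is a limit of $\Theta$ depends only on a jet of $\gamma$, whose order is bounded in terms of $\Theta$ and the type of $\gamma$.
\item A limit of a cylinder of limits of $\Theta$ is a limit of $\Theta$.
\item In Definition~\ref{def:limit}, we may allow further special points over $\bC((z))$, provided that each maps to $V_{\rm reg}$ or has type divisible by $\kappa$.
\item Let $C$ be an effective integral $\bQ$-Cartier divisor, and let $\gamma$ be a limit of $\Theta$ not contained in $C$. Then there is a cylinder $\Theta'$ of limits of $\Theta$ with
\[
A_{V,C}(\Theta')\le A_{V,C}(\Theta),\qquad\ord_{\Theta'}C=\ord_\gamma C,
\]
and $\ord_{\Theta'}\mathfrak b\le\ord_\gamma\mathfrak b$ for every ideal $\mathfrak b$.
\end{enumerate}
\end{lem}

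\begin{proof}
We use a form of the finite-dimensional model of Grinberg--Kazhdan and Drinfeld \cite{Dri02}. We may assume that $V$ is affine, of dimension $N$. Choose $\xi\colon V\to\bA^N$ and a function $h$ with $h\circ\gamma\ne0$, such that $(h\ne0)\subset U$ and $\xi$ is \'etale there. After raising $h$ to a power, the fields $h\,\partial/\partial\xi_i$ are regular on $V$ and logarithmic on $\tilde V$. Finitely many such choices cover $U$, so we can bound $\ord_\gamma h$ in terms of the type of $\gamma$.

For large $K$, the flows of the fields $t^Kh^2\sum c_i(t)\,\partial/\partial\xi_i$ preserve $\Theta$, special points and types. By Newton's lemma, they carry $\gamma$ to every arc that agrees with it to sufficiently high order. This proves (1), and allows us to assume that $\xi\circ\gamma$ is polynomial.

Consider polynomial maps to $\bA^N$ of a large fixed degree which are close to $\xi\circ\gamma$. Along a small circle, each has a unique lift to $V$ close to $\gamma$. Let $\cH$ be the analytic germ of those whose lift extends over the disc. Suppose that a formal deformation of a member of $\cH$ is given independently at each zero of $th$. It can be moved into $\cH$ by the above flows: at each order, divide the variation of $\xi$ by $t^Kh^2$ and keep the remainder.

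Let $H\subset\cH$ be the closure of the set of discs which lie in $\Theta$ at $0$ and have no other special points. Then the limits of $\Theta$ are detected by $H$, and (2) follows. A special point mapping to $V_{\rm reg}$ disappears under a general deformation. A point of type divisible by $\kappa$ disappears by the proof of Lemma~\ref{lem:smooth}, which applies to discs since $H^1$ vanishes on them. This proves (3).

For (4), let $R$ be the ramification divisor of $\xi$. It is $\bQ$-Cartier, and its degree $\rho$ on the discs is constant. The local conditions at the boundedly many zeros of $th$ are independent. So the change of variables formula shows that $H$ has pure codimension $\rho+A_V(\Theta)$ in the space of polynomials.

A general member of $H$ meets $C$ away from $0$ in $e=\ord_\gamma C-\ord_\Theta C$ points, counted with multiplicity. Their $e$ elementary symmetric functions are holomorphic on the normalization of $H$. The zero set of these functions gives a subvariety $H'\ni\gamma$ of codimension at most $e$ in $H$. Let $\Theta'$ be the cylinder defined by sufficiently high jets at $0$ of the general members of $H'$. By (1), it consists of limits.

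It remains to bound $A_V(\Theta')$. At a general member of $H$, the variations of $\xi$ come from sections of $T_U$ away from $0$. So the determinant of any $N$ variations, or fields $h\,\partial/\partial\xi_i$, vanishes there on the pullback of $R$. This remains true at a general member of $H'$, because its tangent vectors lift to local vector fields on a resolution of $H$.

Thus the conditions on the tangent space of $H'$ away from $0$ number at least $\rho-\ord_{\Theta'}R$. At $0$, they number $A_V(\Theta')+\ord_{\Theta'}R$. Therefore $A_V(\Theta')\le A_V(\Theta)+e$, which proves (4).
\end{proof}

\begin{rmk}\label{rmk:subst}
Suppose that $\Gamma(t,z)$ maps $(tz\ne0)$ into $V_{\rm reg}$, and that its arc over $\bC((z))$ lies in $\Theta$. Then $\Gamma(t,t^{K\kappa})$ is a limit of $\Theta$ for $K\gg0$, even if $\Gamma(t,0)$ lies in the singular locus. This follows by applying Lemma~\ref{lem:limit}(3) to $\Gamma(t,(z+t^K)^\kappa)$.
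\end{rmk}

The next lemma refines the plt case of the conjecture. As in \cite{GNS26}, the proof forces a high order of contact with the divisor.

\begin{lem}\label{lem:plt}
Let $D$ be a prime divisor such that $(V,D)$ is plt. Let $\Theta$ be the cylinder of a divisorial valuation centered in $D$. Then there is a cylinder $\Theta_0$ on $D$ with $A_{D,\operatorname{Diff}(0)}(\Theta_0)\le A_{V,D}(\Theta)$, such that every arc on $V$ agreeing with a member of $\Theta_0$ to sufficiently high order is a limit of $\Theta$.
\end{lem}

\begin{proof}
We may assume that $\tilde V$ resolves $(V,D)$. Apply Remark~\ref{rmk:subst} to $\gamma(tz)$ with $\gamma\in\Theta$, and then apply Lemma~\ref{lem:limit}(4). We obtain cylinders $\Theta'$ of limits with $A_{V,D}(\Theta')\le A_{V,D}(\Theta)$ and with $\ord_{\Theta'}D$ arbitrarily large.

Since $(V,D)$ is plt, their types are bounded. So their contact with the strict transform $\tilde D$ eventually exceeds the order $K$ given by Lemma~\ref{lem:limit}(1). Let $\Theta_0$ be the cylinder on $\tilde D$ with the same $K$-jets as $\Theta'$. Then $\codim\Theta_0\le\codim\Theta'-\ord_{\Theta'}\tilde D$, and the assertion follows by adjunction.
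\end{proof}

\begin{rmk}
Suppose that $\mu_r$ acts on $V$. The preceding results also hold for equivariant arcs $\gamma(\tau)$, where $t=\tau^r$ and orders are normalized by $\ord t=1$. Indeed, $\mu_r$ acts on $V\times\bA^2$ freely in codimension one, with weights $(1,1)$ on $\bA^2$. We apply the results to the arcs $(\gamma,\tau a(t),\tau b(t))$ on the quotient and then project. The extra factor contributes $2/r$ to $A$, and limits have the same monodromy as $\Theta$.
\end{rmk}

\begin{prop}\label{prop:cone}
Let $X_0$ be a klt affine cone of dimension $n+1\ge2$, with a canonical form of weight one and a commuting $\mu_r$-action. Let $S_0=\frac1p\dv(s)$ be an invariant integral divisor, where $s$ is a homogeneous function of weight $p$. Let $\Theta_0$ be a cylinder of equivariant arcs, stable under multiplication by units of $\bC[[t]]$, such that $A_{X_0,S_0}(\Theta_0)<n/2$.

Then there is an equivariant map $\Gamma(\tau,z)$ to $X_0$, not contained in $S_0$, with the following properties. It maps $(\tau z\ne0)$ to the smooth locus, its arc over $\bC((z))$ lies in $\Theta_0$, and $\Gamma(\tau,0)$ is a nonzero arc in $S_0$.
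\end{prop}

\begin{proof}
Consider the group acting on $X_0^4$ generated by the diagonal actions of $\bG_m$ and $\mu_r$, and by the scalars $(1,\zeta,\zeta^2,\zeta^3)$ for $\zeta\in\mu_4$. An element acting trivially on two consecutive factors is trivial. So the action is free in codimension one, and the projective quotient $G$ is a klt Fano variety of dimension $4n+3$.

The arcs $(t^{i/4}\gamma_i)_{0\le i\le3}$ with $\gamma_i\in\Theta_0$ define a cylinder $\tilde\Theta$ on $G$, whose center has codimension at least two. If $\lambda$ is their weighted order at the vertex, then
\[
A_G(\tilde\Theta)=\textstyle\sum_i\bigl(A_{X_0}(\Theta_0)+i/4\bigr)-4\lambda .
\]

Apply Theorem~\ref{thm:two} to $\ord_{\tilde\Theta}$, on a resolution which extracts it. After rescaling $t$, we obtain a free section with the same leading term as a general arc of $\tilde\Theta$. Every higher jet with this leading term is then realized by a section with arbitrarily positive normal bundle. This is the inductive step of weak approximation in \cite{HT06}: one blows up the successive jets, attaches lines in the exceptional projective spaces and very free curves in general fibers, and smooths. Hence the two-pointed curves of a suitable degree whose arc at $0$ lies in $\tilde\Theta$ form a family of dimension
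\[
-K_G\cdot\gamma+\dim G-A_G(\tilde\Theta)-A(w),\qquad A(w)\le\tfrac12\dim G .
\]

Lift these curves to $(t^{i/4}\gamma_i)$, where the $\gamma_i$ are equivariant polynomial maps whose arcs at $0$ lie in $\Theta_0$. Let $j$ be the weighted degree in $t$ of the lift, so that $-K_G\cdot\gamma=4(j-\lambda)$. Put $d_i=j-i/4-\ord_{\Theta_0}S_0$. Counting the scalar factor, the lifts form a family of dimension at least
\[
\textstyle\sum d_i-4A_{X_0,S_0}(\Theta_0)+2n+\frac52\ >\ \sum d_i+\frac52 .
\]

On the other hand, $\gamma_i$ meets $S_0$ over at most $\lfloor d_i\rfloor$ nonzero values of $t$, counted with multiplicity. The fractional parts of the $d_i$ sum to at least $\frac32$. So the functions $s\circ\gamma_i$ depend on at most $\sum(\lfloor d_i\rfloor+1)\le\sum d_i+\frac52$ parameters.

Hence there is an affine curve of lifts on which all $s\circ\gamma_i$ are constant. At a point at infinity of this curve, rescale by $\bG_m$ so that the limit exists and is nonzero. The rescaled functions $s\circ\gamma_i$ tend to zero. A factor with nonzero limit gives $\Gamma$.
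\end{proof}

\section{Precise inversion of adjunction in arbitrary dimension}\label{sec:PIA}

We first treat a klt ambient variety. Here $S$ need not be normal or Cartier.

\begin{prop}\label{prop:klt}
Let $X$ be a klt variety, let $S$ be a reduced $\bQ$-Cartier divisor, and suppose that $(X,S+\Delta)$ is log canonical with $\Delta\ge0$. Let $\Sigma\subset S$ be a nonempty closed subset containing no log canonical center of $(X,S)$. Then there are a log canonical place $T$ of $(X,S)$, with center $Z$, and a prime divisor $P$ over $Z$ with center in $\Sigma$, such that
\[
a_P(T)+\tfrac12\codim_SZ\le\mld_\Sigma(X,S+\Delta).
\]
Here $a_P(T)$ is taken with respect to $(X,S+\Delta)$. Moreover, $T$ is either a component of $S$ or the divisor of a plt blow-up at the generic point of $Z$.
\end{prop}

\begin{proof}
Put $a=\mld_\Sigma(X,S+\Delta)$. We use induction on the number of log canonical centers of $(X,S)$. Replace $\Sigma$ by the center of a divisor computing $a$, and shrink $X$ around its generic point. Let $W\supsetneq\Sigma$ be the minimal log canonical center of $(X,S)$, and put $n=\codim_SW$. If $n=0$, then $(X,S)$ is plt and Lemma~\ref{lem:plt} gives the assertion. So we assume $n\ge1$.

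\emph{Step 1: a Fano fibration.}
By tie-breaking \cite[Proposition 8.7.1]{Kol07} and \cite{BCHM10}, there is a plt blow-up $f\colon Y\to X$ whose divisor $T$ is a log canonical place of $(X,S)$ with center $W$. Put $B=\operatorname{Diff}_T(0)$ and $C=S_Y|_T$. Then $(T,B)$ is log Fano of relative dimension $n$ over $W$, and $K_T+B+C\sim_{\bQ,W}0$. The remaining boundary $\Delta_T$ is pulled back from $W$. On the cone $\hat T$ of $(T,B)$, the divisor $C$ pulls back to an integral divisor $\hat C$.

By Lemma~\ref{lem:plt}, there is a prime divisor $D$ over $T$, centered over $\Sigma$, with $a_D(T,B+C+\Delta_T)\le a$. Its restriction to $W$ is $k\ord_P$ for some $k\ge1$ and some $P$. If $a_P(T)+n/2\le a$, we are done. Otherwise
\begin{equation}\label{eq:small}
a_D(T,B+C+\Delta_T)-k\,a_P(T)<n/2 .
\end{equation}
We shall then move $D$ into $C$.

\emph{Step 2: a special fiber.}
Add $a_P(T)$ times the pullback of $P$ to the boundary. Restrict to a general curve transverse to $P$, and make a base change of ramification index $k$. We obtain a sub-lc Calabi--Yau pair over a pointed curve. It has a vertical log canonical place, and $D$ gives a divisor of multiplicity one whose log discrepancy is the left side of \eqref{eq:small}.

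We now argue as in \cite{LX14}. By tie-breaking, perturb $C$ in its $\bQ$-linear system on the generic fiber so that the pair is klt there and has a unique vertical log canonical place $F_0$. We can take $F_0$ to be a log canonical place of the unperturbed pair. On a log resolution, run an MMP contracting the other vertical divisors and the horizontal exceptional divisors. Then pass to the ample model of $C$. We obtain a model $\cF$ with reduced special fiber $F_0$, such that $(\cF,B+F_0)$ is plt and $(\cF,B+C+F_0)$ is crepant to our pair.

Let $\cX$ be the cone defined by $-(K_\cF+B+F_0)$. Let $\cX'$ be its normalized base change of degree $r$, with special fiber $X_0$, and let $S'$ be the divisor on $\cX'$ induced by $C$. For sufficiently divisible $r$:
\begin{itemize}
\item $X_0$ is a reduced klt cone of dimension $n+1$, with a canonical form of weight one;
\item $(\cX',S'+X_0)$ is log canonical;
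\item the ramification index of $\cX'\to\cX$ along $X_0$ is divisible by the integer $\kappa$ of $\hat T$.
\end{itemize}
After multiplication by a power of the base parameter, the natural map $\cX\dashrightarrow\hat T$ is a morphism.

\emph{Step 3: moving the arcs.}
The divisor $D$ lifts to a divisorial cylinder $\Theta$ of $\mu_r$-equivariant arcs on $\cX'$, stable under units. By \eqref{eq:small}, $A_{\cX',S'+X_0}(\Theta)<n/2$. Lemma~\ref{lem:plt} gives a cylinder $\Theta_0$ on $X_0$ with $A_{X_0,S'|_{X_0}}(\Theta_0)<n/2$. We may enlarge $\Theta_0$ so that it is stable under units.

Take $\Gamma$ from Proposition~\ref{prop:cone}. By Remark~\ref{rmk:subst} and Lemma~\ref{lem:limit}(2), it yields limits of $\Theta$ with bounded order along the vertex and arbitrarily large order along $S'$. Lemma~\ref{lem:limit}(4) gives cylinders $\Theta'$ of limits with the same two properties, and with
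\[
\ord_{\Theta'}X_0\le A_{\cX',S'}(\Theta')\le A_{\cX',S'}(\Theta).
\]
So their orders along $X_0$ are bounded. It follows that the images in $\hat T$ of their general arcs still have bounded order along the vertex, and arbitrarily large order along $\hat C$.

These images are limits of the cylinder on $\hat T$ lifting $D$. Indeed, the degenerations in $\cX'$ may be chosen to avoid any given subset of codimension two outside the origin of the disc. They then acquire new special points in $\hat T$ only where they cross $X_0$ at general points. The types there are divisible by $\kappa$, so Lemma~\ref{lem:limit}(3) applies.

Apply Lemma~\ref{lem:limit}(4) to $(\hat T,\hat C)$, and recall that the orders of $\Delta_T$ and $\Sigma$ do not decrease in a limit. Restricting the resulting valuation to $T$, we obtain a divisor of log discrepancy at most $a$ with center in $\Sigma'=f^{-1}(\Sigma)\cap S_Y$.

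\emph{Step 4: induction.}
Easy adjunction gives $\mld_{\Sigma'}(Y,S_Y+T+\Delta_Y)\le a$. No log canonical center of $(Y,S_Y)$ lies in $T$. So these centers are strict transforms of centers of $(X,S)$ other than $W$, and none lies in $\Sigma'$. The induction hypothesis completes the proof.
\end{proof}

\begin{thm}\label{thm:ineq}
The inequality of Theorem~\ref{intro:ineq} holds.
\end{thm}

\begin{proof}
If $\{x\}$ is a log canonical center of $(S,\Delta|_S)$, the term $Z=S$ is zero and there is nothing to prove. Assume that it is not.

Let $f\colon Y\to X$ be the canonical modification. By \cite[Lemma 3.3 and its proof]{NS26c}, the divisor $S_Y=f^*S$ is normal and Cartier, and $K_Y+S_Y+\Gamma=f^*(K_X+S+\Delta)$ for some $\Gamma\ge0$ whose support contains the exceptional locus. No log canonical center of $(Y,S_Y)$ lies in $\Supp\Gamma$. By inversion of adjunction \cite[Theorem 4.9]{Kol13}, each of them therefore maps birationally to $S$, or to a log canonical center of $(S,\Delta|_S)$ not contained in $\Supp\Delta$. Now apply Proposition~\ref{prop:klt} with $\Sigma=f^{-1}(x)$.
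\end{proof}

\begin{thm}\label{thm:PIA}
Conjecture~\ref{conj} holds if $\dim_xS^{\rm nk}\le\frac13\dim S$, or if $\mld_x(X,S+\Delta)\le\frac65$.
\end{thm}

\begin{proof}
Put $a=\mld_x(X,S+\Delta)$ and $b=\mld_x(S,\Delta|_S)$. By \cite{Kaw07}, we may assume that the pair is log canonical. We must show $b\le a$.

In the first case, let $Z\ne S$ be a center as in Theorem~\ref{intro:ineq}. The minimal log discrepancy of $(S,\Delta|_S)$ at a general closed point of $Z$ is $\dim Z$. Since it is lower semi-continuous on closed points \cite[Theorem 1.1]{Lan26}, \cite{Liu26}, we have $b\le\dim Z\le\frac12\codim_SZ$. Theorem~\ref{thm:ineq} then gives $b\le a$.

In the second case, take $Z$, $T$ and $P$ from the proof of Theorem~\ref{thm:ineq}, and put $c=a_P(T)$. We may assume $Z\ne S$. Then $\codim_SZ=2$ and $1+c\le a$, so $c\le\frac15$. It suffices to show
\[
b\le\max\{6c,\ 1+c\}.
\]

Use the model $\cF$ of Step 2 above, with $k=1$. Let $(F,B+C)$ be its generic fiber over $K=\bC((t))$. The curve $\bar C=\Supp C$ is geometrically connected and has coefficient one in $B+C$. Geometrically, it is a chain of smooth rational curves, a cycle of rational curves, or a smooth curve of genus one.

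By easy adjunction, vertical divisors over $\bar C$ or over its nodes give upper bounds for $b$. A divisor of multiplicity $e$ and log discrepancy $w$ with respect to $(\cF,B+C+F_0)$ gives $b\le ec+w$. The closures of $\bar C$ and of its nodes meet $F_0$, so each has a vertical log canonical place. In particular, a node of degree $e$ over $K$ gives $b\le ec$. This settles the case of a reducible chain, where $e\le2$.

Suppose that $\bar C\cong\bP^1_K$. Choose a smooth model whose special fiber has minimal log discrepancy $w$. The horizontal boundary has multiplicity at most one at every point, since otherwise an elementary transformation would lower $w$. So the horizontal boundary is log canonical. As there is a vertical log canonical place, we get $w\le1$ and $b\le c+1$.

In the remaining cases, $\bar C$ has arithmetic genus one. On the minimal resolution of the rational surface $F$, it gives a reduced anticanonical curve $\tilde C$ of the same kind. There is a line bundle $L$ over $K$ with $1\le L\cdot\tilde C\le6$. To see this, run an MMP over $K$. It ends with a conic bundle, or with a del Pezzo surface of Picard rank one and degree $1,\dots,6$, $8$ or $9$. In degrees $8$ and $9$, the canonical class is divisible by $2$ and $3$ respectively, since $K$ has trivial Brauer group.

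Suppose that $\tilde C$ is a cycle. The Galois group acts on it through a reflection, or through a rotation whose order divides $L\cdot\tilde C$. So a node has degree at most six, and $b\le6c$.

Finally, suppose that $\tilde C$ is smooth, and consider its minimal model. A component of multiplicity one in the special fiber has $w<1$. If there is none, the fiber is of Kodaira type ${}_eI_h$ with $e$ dividing $L\cdot\tilde C$. Its components have $w=0$, and again $b\le6c$.
\end{proof}

We finish with two variants of the counterexample of \cite{NS26b}. In both, blowing up the vertex of the cone gives a log resolution of the cover, so the log discrepancies are computed by ages.

\begin{eg}\label{eg:third}
Let $r\ge3$ and $d>r/2$. Put
\[
X=(\bA^r\times\bA^d)\big/\tfrac1r(0,1,\dots,r-1;1,\dots,1),\qquad S=(x_1^r+\dots+x_r^r=0),
\]
and let $x$ be the origin. The only proper log canonical center of $S$ is $Z=\bA^d/\mu_r$. It has codimension $r-1$, and $\mld_x(Z)=d/r$. The generator of $\mu_r$ gives $\mld_x(X,S)\le\frac{r-1}2+\frac dr$.

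Its $k$-th power has a fixed point on the projective Fermat hypersurface exactly when $h=\gcd(k,r)\ge2$. The age there is $(r-h)/2$. Hence
\[
\mld_x(S)=\min_{h\mid r,\ h\ge2}\Bigl(\frac{r-h}2+\frac{dh}r\Bigr)>\frac{r-1}2+\frac dr .
\]
So Conjecture~\ref{conj} fails, and equality holds in Theorem~\ref{intro:ineq}.

For $r=2d-1$, we have $\dim S^{\rm nk}=(\dim S+2)/3$. Thus the constant $\frac13$ is optimal. Our results leave open the single intermediate case $\dim S^{\rm nk}=(\dim S+1)/3$.
\end{eg}

\begin{eg}\label{eg:six}
Let $F$ be the toric del Pezzo surface of degree six, with $\mu_6$ acting by rotation of the hexagon. Let $C$ be the anticanonical curve on which the sum of the six vertex monomials equals a general constant. It is smooth, and $\mu_6$ acts on it by translations, hence freely.

Let $\hat C\subset\hat F$ be the anticanonical cones, and let $d\ge2$. Put $X=(\hat F\times\bA^d)/\mu_6$ and $S=(\hat C\times\bA^d)/\mu_6$, where $\mu_6$ acts on $\bA^d$ by scalars. For $\frac65<b\le2$, let $\Delta$ be induced by a general form of degree $6d$ on $\bA^d$, with coefficient $(d-b)/6d$.

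Since $\mu_6$ acts freely on $C$, we have $\mld_x(S,\Delta|_S)=b$. The identity of the torus of $F$ is a fixed point of age one, so
\[
\mld_x(X,S+\Delta)\le1+b/6<b .
\]
Letting $b$ tend to $\frac65$ shows that the constant $\frac65$ is optimal in every dimension at least five.
\end{eg}

\begin{thebibliography}{BCHM10}

\bibitem[BCHM10]{BCHM10} C. Birkar, P. Cascini, C. D. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010), 405--468.

\bibitem[CT26]{CT26} J.-C. Chen and H.-H. Tseng, \emph{Rational curves on Campana orbifolds}, arXiv:2611.15191.

\bibitem[Dri02]{Dri02} V. Drinfeld, \emph{On the Grinberg--Kazhdan formal arc theorem}, arXiv:math/0203263.

\bibitem[Dub96]{Dub96} B. Dubrovin, \emph{Geometry of 2D topological field theories}, Lecture Notes in Math. \textbf{1620}, Springer, 1996, 120--348.

\bibitem[ELM04]{ELM04} L. Ein, R. Lazarsfeld and M. Musta\c{t}\u{a}, \emph{Contact loci in arc spaces}, Compos. Math. \textbf{140} (2004), 1229--1244.

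\bibitem[EM04]{EM04} L. Ein and M. Musta\c{t}\u{a}, \emph{Inversion of adjunction for local complete intersection varieties}, Amer. J. Math. \textbf{126} (2004), 1355--1365.

\bibitem[EMY03]{EMY03} L. Ein, M. Musta\c{t}\u{a} and T. Yasuda, \emph{Jet schemes, log discrepancies and inversion of adjunction}, Invent. Math. \textbf{153} (2003), 519--535.

\bibitem[FH23]{FH23} O. Fujino and K. Hashizume, \emph{Adjunction and inversion of adjunction}, Nagoya Math. J. \textbf{249} (2023), 119--147.

\bibitem[Giv96]{Giv96} A. Givental, \emph{Equivariant Gromov--Witten invariants}, Internat. Math. Res. Notices (1996), 613--663.

\bibitem[GNS26]{GNS26} Y. Gongyo, Y. Nakamura and K. Shibata, \emph{Lower semi-continuity of minimal log discrepancies implies precise inversion of adjunction for dlt pairs}, arXiv:2612.20564.

\bibitem[HT06]{HT06} B. Hassett and Y. Tschinkel, \emph{Weak approximation over function fields}, Invent. Math. \textbf{163} (2006), 171--190.

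\bibitem[Kaw07]{Kaw07} M. Kawakita, \emph{Inversion of adjunction on log canonicity}, Invent. Math. \textbf{167} (2007), 129--133.

\bibitem[Kol92]{Kol92} J. Koll\'ar et al., \emph{Flips and abundance for algebraic threefolds}, Ast\'erisque \textbf{211} (1992).

\bibitem[Kol07]{Kol07} J. Koll\'ar, \emph{Kodaira's canonical bundle formula and adjunction}, in: Flips for 3-folds and 4-folds, Oxford Univ. Press, 2007, 134--162.

\bibitem[Kol13]{Kol13} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Univ. Press, 2013.

\bibitem[Lan26]{Lan26} A. Landi, \emph{Minimal log discrepancies are lower semicontinuous and bounded}, arXiv:2611.30971.

\bibitem[LX14]{LX14} C. Li and C. Xu, \emph{Special test configuration and K-stability of Fano varieties}, Ann. of Math. \textbf{180} (2014), 197--232.

\bibitem[Liu26]{Liu26} J. Liu, \emph{Lower semicontinuity of minimal log discrepancies}, preprint, December 2026.

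\bibitem[NS26a]{NS26a} Y. Nakamura and K. Shibata, \emph{Inversion of adjunction for quotient singularities III: semi-invariant case}, J. Lond. Math. Soc. \textbf{113} (2026), e70545.

\bibitem[NS26b]{NS26b} Y. Nakamura and K. Shibata, \emph{A counterexample to the PIA conjecture for minimal log discrepancies}, Duke Math. J. \textbf{175} (2026), 1715--1736.

\bibitem[NS26c]{NS26c} Y. Nakamura and K. Shibata, \emph{Precise inversion of adjunction in dimension four}, arXiv:2611.38971.

\bibitem[Xu26]{Xu26} Z. Xu, \emph{Free rational curves on singular Fano varieties}, arXiv:2611.30137.

\end{thebibliography}

\end{document}
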